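\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Restricted intersections modulo a composite number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\makeatletter
\def\paragraph{\@startsection{paragraph}{4}%
  \z@\z@{-\fontdimen2\font}%
  {\normalfont\bfseries}}
\makeatother

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainlemma}{Main lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ind}[1]{\mathbf{1}[#1]}
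\DeclareMathOperator{\topc}{top}

\begin{document}
\begin{abstract}
Fix a modulus $\ell$ and a set $L$ of residues. Consider families of subsets of an $n$-element set in which the sizes of pairwise intersections lie in $L$ modulo $\ell$, while the sizes of the sets do not.
For $L=\{0\}$ these are the $\ell$-Oddtowns, whose maximum size is linear in $n$ and was found asymptotically by Bukh, Chao and Zheng.
When $\ell$ is a prime power the size is polynomial for every $L$, but Grolmusz's construction gives superpolynomial families with $\ell=6$ and $\abs{L}=3$.
We determine all pairs $(\ell,L)$ for which a polynomial bound holds: it holds if and only if $L$ is the product of its reductions modulo the prime-power factors of $\ell$.
In every other case we construct families of size $\exp\bigl((\log n)^{1+\Omega_\ell(1)}\bigr)$.
In particular, two residues are enough for superpolynomial growth whenever $\ell$ is not a prime power.
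As consequences, we obtain $3$-restricted matching vector families of superpolynomial size, and three-query locally decodable codes of subexponential length over every field.
\end{abstract}
\maketitle

\section{Introduction}

A recurring principle in extremal set theory is that a family of subsets of $[n]:=\{1,\dotsc,n\}$ must be small if a congruence tells the sizes of its members apart from the sizes of their intersections. The Oddtown theorem of Berlekamp \cite{Ber} and Graver \cite{Gra} is the basic instance, and the theorem of Frankl and Wilson \cite{FW} is the best known one. Both are proved by counting dimensions over a prime field. Frankl and Wilson asked whether a similar bound holds for composite moduli.

Two very different answers are known. The Oddtown bound changes only by a constant factor, which was recently determined by Bukh, Chao and Zheng \cite{BCZ}. On the other hand, Grolmusz \cite{Gro} showed that the Frankl--Wilson bound can fail by more than any polynomial. His families became the basis of constructions of locally decodable codes \cite{Efr,DGY} and of private information retrieval schemes \cite{DG}.

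In this paper we find the boundary between these two kinds of behavior. Given $\ell\geq2$ and $L\subset\ZZ/\ell\ZZ$, call a family $\cA\subset 2^{[n]}$ an \emph{$(\ell,L)$-Oddtown} if
\begin{itemize}
  \item $\abs{A}\bmod\ell$ lies outside $L$ whenever $A\in\cA$, and
  \item $\abs{A\cap A'}\bmod\ell$ lies in $L$ whenever $A,A'\in\cA$ are different.
\end{itemize}
We write $f_{\ell,L}(n)$ for the largest size of such a family.

\medskip
\paragraph{Known bounds.}
Write $\ell=Q_1\dotsb Q_\omega$, where the $Q_i=p_i^{\alpha_i}$ are powers of distinct primes. For $L=\{0\}$ we have $f_{\ell,L}(n)=(\omega+o(1))n$ by \cite{BCZ}; see \cite{Zha} for a sharper upper bound. For general $L$, the bound is $O(n^{\abs{L}})$ if $\ell$ is a prime \cite{FW,DFS}, and Babai, Frankl, Kutin and \v{S}tefankovi\v{c} \cite{BFKS} proved the bound $O(n^{2^{\abs{L}-1}})$ if $\ell$ is a prime power.

For other moduli one can try to work with one prime power at a time. Put
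\[
  \overline L:=\{\lambda\in\ZZ/\ell\ZZ:\text{for each }i\in[\omega]\text{ some }\mu\in L\text{ satisfies }\lambda\equiv\mu\!\!\pmod{Q_i}\}.
\]
Under the Chinese remainder theorem, $\overline L$ is the product of the reductions of $L$ modulo $Q_1,\dotsc,Q_\omega$. We call $L$ a \emph{box} if $L=\overline L$. If $L$ is a box, then an $(\ell,L)$-Oddtown splits into $\omega$ families to which the prime-power bound applies, and so $f_{\ell,L}(n)$ is polynomially bounded.

Superpolynomial families have been known for some special sets $L$ that are not boxes. For $\ell=6$, the construction of Grolmusz \cite{Gro}, simplified by Kutin \cite{Kut}, gives
\begin{equation}\label{eq:grolmusz}
  f_{6,\{1,3,4\}}(n)\geq\exp\Bigl(\Omega\Bigl(\frac{(\log n)^2}{\log\log n}\Bigr)\Bigr).
\end{equation}
Its sets have size divisible by $6$. Three residues occur because an intersection size may be nonzero modulo $2$ only, modulo $3$ only, or modulo both.

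Thus the first undecided case is $\abs{L}=2$, immediately after Oddtown. It has been studied under the name of \emph{$3$-restricted matching vector families} \cite{ADLOS,Sar}. Saraogi \cite{Sar} proved the upper bound $2^{O_\ell(\sqrt{n\log n})}$ for these, and reports that Aggarwal and Obremski obtained it independently. To our knowledge, no superpolynomial lower bound with two residues was known for any fixed modulus. For upper bounds with arbitrary $L$, see \cite{BDL} together with \cite{GGMT}, and the recent improvement in \cite{LEE}.

\medskip
\paragraph{New results.}
We show that a polynomial bound holds only when working with one prime power at a time already gives one.

\begin{theorem}\label{thm:dichotomy}
  Let $\ell\geq2$ and $L\subset\ZZ/\ell\ZZ$. Then $f_{\ell,L}(n)$ is bounded by a polynomial in $n$ if and only if $L$ is a box.
\end{theorem}

The substance of this theorem is the following construction.

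\begin{theorem}\label{thm:construction}
  For every $\ell$ with $\omega\geq2$ there is $\varepsilon=\varepsilon(\ell)>0$, with $\varepsilon=1/6$ if $\omega=2$, such that the following holds. Let $L\subset\ZZ/\ell\ZZ$ and $\lambda\in\overline L\setminus L$. For all sufficiently large $n$ there is a family of
  \[
    \exp\Bigl(\Omega_\ell\Bigl(\frac{(\log n)^{1+\varepsilon}}{(\log\log n)^{\varepsilon}}\Bigr)\Bigr)
  \]
  subsets of $[n]$, all of the same size congruent to $\lambda$ modulo $\ell$, whose pairwise intersections have sizes in $L$ modulo $\ell$.
\end{theorem}

For example, $\{0,1\}$ is never a box when $\omega\geq2$. So, if the Oddtown rules are changed by moving the single residue $1$ from the permitted sizes to the permitted intersections, the maximum jumps from linear to superpolynomial.

The choice $\ell=pq$, $L=\{p,q\}$, $\lambda=0$ has three consequences. A \emph{matching vector family} of size $K$ in $(\ZZ/m\ZZ)^n$ consists of vectors $u_1,\dotsc,u_K$ and $v_1,\dotsc,v_K$ such that $u_i\cdot v_j=0$ exactly when $i=j$. It is \emph{$3$-restricted} if the products $u_i\cdot v_j$ take at most three values, including~$0$.

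\begin{corollary}\label{cor:mv}
  If $m$ has at least two distinct prime factors and $n$ is large, then $(\ZZ/m\ZZ)^n$ contains a $3$-restricted matching vector family of size $\exp\bigl(\Omega_m\bigl((\log n)^{7/6}/(\log\log n)^{1/6}\bigr)\bigr)$.
\end{corollary}

Over any one field, the ranks of the adjacency matrices of a $K$-vertex graph and of its complement add up to at least $K-1$. Over two different fields both ranks can be $K^{o(1)}$.

\begin{corollary}\label{cor:graph}
  Let $p\neq q$ be primes. For every large $K$ there is a $K$-vertex graph such that its adjacency matrix over $\FF_p$, and the adjacency matrix of its complement over $\FF_q$, both have rank at most $\exp\bigl(O_{p,q}\bigl((\log K)^{6/7}(\log\log K)^{1/7}\bigr)\bigr)$.
\end{corollary}

\begin{corollary}\label{cor:ldc}
  For every field $\FF$ and every large $K$ there is a linear code $\cC\colon\FF^K\to\FF^N$ of length
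  \[
    N\leq\exp\exp\bigl(O\bigl((\log K)^{6/7}(\log\log K)^{1/7}\bigr)\bigr)
  \]
  with the following property. Given $i\in[K]$ and a word that differs from $\cC(\xi)$ in at most $\delta N$ places, a randomized decoder reads three places and returns $\xi_i$ with probability at least $1-45\delta$.
\end{corollary}

Over finite alphabets shorter three-query codes are known, by the work of Efremenko \cite{Efr} following Yekhanin \cite{Yek}, and much shorter ones appear in the recent preprint \cite{PSM}. The point of Corollary~\ref{cor:ldc} is that $\FF$ is arbitrary. Efremenko's construction applied to \eqref{eq:grolmusz} makes four queries in general, and saves one of them through an identity in a special finite field. We know of no earlier three-query codes of subexponential length over $\mathbb{Q}$ or $\mathbb{R}$.

\medskip
\paragraph{Polynomials with the same zeros in different characteristics.}
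Behind \eqref{eq:grolmusz} is a symmetric polynomial modulo $6$ of degree $O(\sqrt k)$, found by Barrington, Beigel and Rudich \cite{BBR}, that vanishes at the origin and nowhere else on $\{0,1\}^k$. A symmetric polynomial with only two values away from the origin, and a third one at the origin, must have linear degree (see Remark~\ref{rem:symmetric}). Most of the paper is therefore spent on a different, recursive construction.

\begin{mainlemma}[Version for two primes]
  For primes $p\neq q$ there are polynomials in $k$ variables, one over $\FF_p$ and one over $\FF_q$, both of degree $O_{p,q}(k^{6/7})$, whose zero sets in $\{0,1\}^k$ differ in exactly one point.
\end{mainlemma}

For $p=q$ this would require degree $\Omega_p(k)$. We have not tried to optimize the exponent $6/7$, and we do not know whether it can be lowered to $1/2$, which would match \eqref{eq:grolmusz}.

\medskip
\paragraph{Paper organization.}
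Section~\ref{sec:lower} contains the proof of the main lemma (Lemma~\ref{lem:main}) and of Theorem~\ref{thm:construction}. In Section~\ref{sec:upper} we recall the short proof of the polynomial bound for boxes, which completes Theorem~\ref{thm:dichotomy}. The three corollaries are derived in Section~\ref{sec:consequences}.

\section{The lower bound}\label{sec:lower}

Throughout this section $\omega\geq2$, and $\Pi:=\{p_1,\dotsc,p_\omega\}$. Implied constants may depend on $\ell$, and logarithms are binary. Call a tuple of functions $F_p\colon\{0,1\}^k\to\FF_p$, indexed by $p\in\Pi$, \emph{consistent} if at each \emph{nonzero} point of $\{0,1\}^k$ either all of them vanish or none does. Our goal is the following.

\begin{lemma}[Main lemma]\label{lem:main}
  There is $c=c(\ell)\in(0,1)$, with $c=1/7$ if $\omega=2$, such that for every $k\geq1$ and every $(e_p)_{p\in\Pi}\in\{0,1\}^\Pi$ there is a consistent tuple $(F_p)_{p\in\Pi}$ on $\{0,1\}^k$ in which $F_p(0)=e_p$ and $F_p$ is a polynomial over $\FF_p$ of degree $O(k^{1-c})$.
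\end{lemma}

We start with the constants $e_p$, and add $E$ blocks of $B$ variables each. When the new block $y$ is zero we keep the old functions. When $y\neq0$ we have to make the functions agree on all values of the old variables $x$, including $x=0$. For this we write each $F_p$ as a long sum of $0$--$1$ valued pieces, each of which has small degree in the \emph{other} characteristics. We multiply the pieces by functions of $y$ of degree $O(B/E)$, chosen so that a nonzero $y$ leaves fewer than $E$ pieces alive, all belonging to one prime. A sum of so few pieces can be evaluated in every other characteristic, so the other functions can copy its zero set.

The copying has degree $O(B)$, but it is \emph{added} to the old function, so this cost does not accumulate. Only the multipliers accumulate, and together they contribute $O(B)$. We end with $EB$ variables and degree $O(B)$. It remains to keep $B$ polynomial in $E$, and this is done by building all pieces out of shallow decision trees.

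\subsection{Degree and depth}\label{sec:degree}
Every function $F\colon\{0,1\}^k\to\FF_p$ is given by a unique multilinear polynomial, whose degree we denote by $\deg_pF$. A \emph{Boolean} function is one with values in $\{0,1\}$; we may regard it as a function into $\ZZ$ or into any $\FF_p$. We write $\ind{\,\cdot\,}$ for the indicator of a condition, and $\abs{x}$ for the number of ones in $x$.

A Boolean function has \emph{depth at most $\tau$} if it is computed by a decision tree of depth $\tau$, that is, if its value can always be found by reading at most $\tau$ variables adaptively. Such a function is the sum of the indicators of the accepting leaves, so its degree is at most $\tau$ in \emph{every} characteristic.

For $b\colon\{0,1\}^d\to\ZZ$, the coefficient of $x_1\dotsb x_d$ in the multilinear expansion of $b$ is
\begin{equation}\label{eq:top}
  \topc(b):=\sum_{x\in\{0,1\}^d}(-1)^{d-\abs{x}}b(x).
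\end{equation}

We also use a standard fact about binomial coefficients.

\begin{lemma}\label{lem:binomial}
  Let $Q>1$ be a power of a prime $p$, and let $\lambda\in\ZZ$. There are integers $c_0,\dotsc,c_{Q-1}$ such that $\ind{m\equiv\lambda\bmod Q}\equiv\sum_{j<Q}c_j\binom mj\pmod p$ for all $m\in\ZZ$.
\end{lemma}

\begin{proof}
  Since $p$ divides $\binom Qj$ for $0<j<Q$, Vandermonde's identity shows that $\binom{m-\lambda-1}{Q-1}\bmod p$ has period $Q$ as a function of $m$. For $\lambda<m\leq\lambda+Q$ this binomial coefficient equals $\ind{m=\lambda+Q}$. Hence it is congruent to the required indicator for all $m$. By Vandermonde's identity again, it equals $\sum_{j<Q}\binom{-\lambda-1}{Q-1-j}\binom mj$.
\end{proof}

\subsection{Three kinds of Boolean functions}\label{sec:ingredients}
The first kind selects at most one prime. These are the polynomials of Barrington, Beigel and Rudich \cite{BBR}.

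\begin{lemma}\label{lem:select}
  For every $R\geq1$ there are Boolean functions $g_p$ on $\{0,1\}^R$, for $p\in\Pi$, such that $g_p(0)=1$ and $\deg_pg_p\leq p\sqrt R$, and at each nonzero point at most one of them equals $1$.
\end{lemma}

\begin{proof}
  Let $m_p$ be the least power of $p$ that exceeds $\sqrt R$, and put $g_p(z):=\ind{m_p\text{ divides }\abs{z}}$. The function $\binom{\abs{z}}{j}$ is the $j$-th elementary symmetric polynomial in $z$, so Lemma~\ref{lem:binomial} gives $\deg_pg_p<m_p\leq p\sqrt R$. If $g_p(z)=g_q(z)=1$ with $p\neq q$, then $\abs{z}$ is divisible by $m_pm_q>R$, and so $z=0$.
\end{proof}

The second kind selects few pieces. It comes from the Reed--Solomon code.

\begin{lemma}\label{lem:sparsify}
  Let $p$ be a prime, let $E,s\geq1$, and let $K\leq2^s$. There are Boolean functions $h_1,\dotsc,h_K$ on $\{0,1\}^{Es}$ such that $h_a(0)=1$ and $\deg_ph_a\leq ps$ for all $a$, and at each nonzero point fewer than $E$ of them equal $1$.
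\end{lemma}

\begin{proof}
  Fix an $\FF_p$-linear isomorphism $y\mapsto\rho_y$ from $\FF_p^{Es}$ to the space of polynomials of degree less than $E$ over $\FF_{p^s}$. Choose distinct $\theta_1,\dotsc,\theta_K\in\FF_{p^s}$, and put $h_a(y):=\ind{\rho_y(\theta_a)=0}$. The equation $\rho_y(\theta_a)=0$ says that $s$ linear forms $\Lambda_1,\dotsc,\Lambda_s$ over $\FF_p$ vanish at $y$, so $h_a=\prod_{i=1}^s(1-\Lambda_i^{p-1})$. If $y\neq0$, then $\rho_y$ is nonzero and has fewer than $E$ roots.
\end{proof}

The third kind supplies the pieces themselves. We need a function that has full degree modulo one prime and small degree modulo all the others. This is the counterpart for polynomials of the matrices in \cite{BCZ} that have full rank at one prime factor of $\ell$ and small rank at the others. For two primes it is the familiar behavior of modular counting \cite{Smo,GLS}. For more primes we amplify a gap in degrees by composition, as in \cite{NS}.

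\begin{lemma}\label{lem:basis}
  There are constants $C_0\geq1$ and $\gamma\in[0,1)$ depending only on $\ell$, with $\gamma=0$ if $\omega=2$, such that for every $p\in\Pi$ and $d\geq1$ some Boolean function $b$ on $\{0,1\}^d$ has the following properties.
  \begin{enumerate}
    \item[(i)] $\deg_qb\leq C_0d^\gamma$ for every $q\in\Pi\setminus\{p\}$.
    \item[(ii)] Every function $\phi\colon\{0,1\}^d\to\FF_p$ is a sum of at most $p2^d$ functions, each obtained from $b$ by replacing some of its arguments with constants.
  \end{enumerate}
\end{lemma}

\begin{proof}
  We first show that (ii) holds whenever $p\nmid\topc(b)$. Let $S\subset[d]$. By \eqref{eq:top}, $\topc(b)$ is a signed sum of the top coefficients of the functions on $\{0,1\}^S$ obtained by fixing the variables outside $S$. So one of these restrictions, say $b_S$, has top coefficient not divisible by $p$. Over $\FF_p$, the function $b_S$ is a nonzero multiple of $\prod_{i\in S}x_i$ plus monomials indexed by proper subsets of $S$. Hence the $2^d$ functions $b_S$ form a basis of the space of functions $\{0,1\}^d\to\FF_p$. Expanding $\phi$ in this basis, with coefficients in $\{0,\dotsc,p-1\}$, gives (ii).

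  Suppose that $\Pi=\{p,q\}$. For $0\leq j<q$, the function $\ind{\abs{x}\equiv j\bmod q}$ has degree at most $q-1$ over $\FF_q$. By \eqref{eq:top}, its top coefficient is the coefficient of $Z^j$ in the remainder of $(Z-1)^d$ modulo $Z^q-1$. In characteristic $p$ the polynomial $Z^q-1$ has $q\geq2$ distinct roots, so it does not divide $(Z-1)^d$. Therefore some $j$ gives a top coefficient that is not divisible by $p$.

  For general $\Pi$, fix $m$ with $2^{m-1}\geq\ell$. Let $b^{(1)}$ be the indicator of a set of exactly $\prod_{q\in\Pi\setminus\{p\}}q$ points of even weight in $\{0,1\}^m$. Then $\topc(b^{(1)})$ is divisible by each $q\in\Pi\setminus\{p\}$ and not by $p$. In particular, $\deg_qb^{(1)}\leq m-1$ for these $q$. Define $b^{(t+1)}$ by substituting into $b^{(1)}$ copies of $b^{(t)}$ on $m$ disjoint sets of variables. Then $b^{(t)}$ has $m^t$ variables, $\deg_qb^{(t)}\leq(m-1)^t$, and
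  \[
    \topc(b^{(t+1)})=\topc(b^{(1)})\topc(b^{(t)})^m,
  \]
  so $p\nmid\topc(b^{(t)})$ for all $t$. Take the least $t\geq1$ with $m^t\geq d$. As in the first paragraph, $b^{(t)}$ has a restriction $b$ to $d$ variables with $p\nmid\topc(b)$. With $\gamma:=\log(m-1)/\log m$ we get $\deg_qb\leq(m^t)^\gamma\leq md^\gamma$.
\end{proof}

\subsection{Adding a block of variables}\label{sec:block}
The induction carries more information than the degree.

\begin{definition}\label{def:term}
  A function $\{0,1\}^k\to\FF_p$ is a \emph{term of type $(d,\tau,D)$} if it can be written as $\phi(u_1,\dotsc,u_d)$, where $\phi\colon\{0,1\}^d\to\FF_p$ is arbitrary and the \emph{inputs} $u_1,\dotsc,u_d$ are Boolean functions such that
  \begin{itemize}
    \item every $u_m$ has depth at most $\tau$, and
    \item $\deg_p\prod_{m\in S}u_m\leq D$ for every $S\subset[d]$.
  \end{itemize}
\end{definition}

Expanding $\phi$ as a multilinear polynomial shows that such a term has degree at most $D$. A term remains a term if we increase $d$, $\tau$ or $D$, because we may add constant inputs.

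We now fix the parameters. Let $E\geq2$ be an integer. With $C_0$ and $\gamma$ as in Lemma~\ref{lem:basis}, put
\[
  \kappa:=\Bigl\lceil\bigl(C_0(6\ell E^2)^\gamma\bigr)^{1/(1-\gamma)}\Bigr\rceil,
  \qquad G:=2E\kappa,
  \qquad R:=EG.
\]
Then
\begin{equation}\label{eq:kappa}
  C_0(3\ell R)^\gamma=C_0(6\ell E^2)^\gamma\kappa^\gamma\leq\kappa,
  \qquad \sqrt R\leq G,
  \qquad R=\Theta\bigl(E^{2/(1-\gamma)}\bigr).
\end{equation}
Since $E\kappa=R/(2E)$ and $\log(3\ell ER+1)=O(\log E)$, there is a positive integer $C_1$, depending only on $\ell$, such that
\begin{equation}\label{eq:count}
  \ell\,2^{(3\ell+1)R}+\omega R\,(3\ell ER+1)^{E\kappa}\leq2^{C_1R}.
\end{equation}
Put
\[
  s:=C_1RE,\qquad\beta:=Es,\qquad B:=R\beta,
  \qquad\text{so that}\qquad Rs=G\beta=B/E.
\]
A block will consist of $R$ strings of $\beta$ variables, arranged in $G$ groups of $E$ strings. Finally, for $0\leq t\leq E$ let
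\[
  d_t:=3R+2\ell Gt,\qquad\tau_t:=(E+t)\beta,\qquad D_t:=2B+2\ell tB/E.
\]
Note that $d_t\leq3\ell R$ and $\tau_t\leq2E\beta$.

\begin{proposition}\label{pro:induction}
  Let $(e_p)_{p\in\Pi}\in\{0,1\}^\Pi$. For each $t=0,1,\dotsc,E$ there is a consistent tuple $(F_p)_{p\in\Pi}$ on $\{0,1\}^{tB}$ such that $F_p(0)=e_p$, and each $F_p$ is a sum of at most $2^{C_1Rt}$ terms of type $(d_t,\tau_t,D_t)$.
\end{proposition}

\begin{proof}
  For $t=0$ the cube has no nonzero point, and we take the constants $F_p=e_p$. Suppose that $t<E$ and that $(F_p)$ is a tuple as in the statement, in variables $x\in\{0,1\}^{tB}$. Write $d:=d_t$.

  \smallskip
  \emph{Step 1: splitting into pieces.}
  For $p\in\Pi$, let $b_p$ be the function on $\{0,1\}^d$ given by Lemma~\ref{lem:basis}. By \eqref{eq:kappa},
  \begin{equation}\label{eq:cross}
    \deg_pb_q\leq\kappa\qquad\text{for all distinct }p,q\in\Pi.
  \end{equation}
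  Applying Lemma~\ref{lem:basis}(ii) to the outer function $\phi$ of each term of $F_p$, we obtain
  \begin{equation}\label{eq:pieces}
    F_p(x)=\sum_{a=1}^{K_p}b_p\bigl(u^p_{a,1}(x),\dotsc,u^p_{a,d}(x)\bigr)\quad\text{in }\FF_p,
    \qquad K_p\leq\ell\,2^{3\ell R}\,2^{C_1Rt}.
  \end{equation}
  For fixed $a$, the functions $u^p_{a,1},\dotsc,u^p_{a,d}$ are the inputs of a single term, with some of them replaced by constants. So each has depth at most $\tau_t$, and every product of some of them has degree at most $D_t$ over $\FF_p$. By \eqref{eq:count} we have $K_p\leq2^{C_1R(t+1)}\leq2^s$.

  \smallskip
  \emph{Step 2: the new functions.}
  The new variables are $y=(y_1,\dotsc,y_R)$, where $y_r\in\{0,1\}^\beta$. Put $z_r:=\ind{y_r\neq0}$ and $z:=(z_1,\dotsc,z_R)$. Partition $[R]$ into sets $I_1,\dotsc,I_G$ of size $E$. Take the functions $g_p$ from Lemma~\ref{lem:select}. For each $p$, take the functions $h^p_1,\dotsc,h^p_{K_p}$ on $\{0,1\}^\beta$ from Lemma~\ref{lem:sparsify}, and put
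  \[
    H^p_{a,j}(y):=\prod_{r\in I_j}h^p_a(y_r)\qquad(a\in[K_p],\ j\in[G]).
  \]
  Define an $\FF_p$-valued function $X_p$ and a Boolean function $J_p$ by
  \begin{align*}
    X_p(x,y)&:=\sum_{a=1}^{K_p}H^p_{a,1}(y)\dotsb H^p_{a,G}(y)\;b_p\bigl(u^p_{a,1}(x),\dotsc,u^p_{a,d}(x)\bigr),\\
    J_p(x,y)&:=\ind{y\neq0}\;g_p(z)\;\ind{X_p(x,y)\neq0}.
  \end{align*}
  The new tuple is
  \begin{equation}\label{eq:recursion}
    F'_p(x,y):=g_p(z)X_p(x,y)+\sum_{q\in\Pi\setminus\{p\}}J_q(x,y)\quad\text{in }\FF_p.
  \end{equation}

  \smallskip
  \emph{Step 3: consistency.}
  If $y=0$, then all $g_p(z)$ and all $H^p_{a,j}(y)$ equal $1$, and all $J_q$ vanish. Hence $F'_p(x,0)=F_p(x)$. This gives the required values at the origin, and consistency at the points $(x,0)$ with $x\neq0$.

  Now let $y\neq0$, and let $x$ be arbitrary. Then $z\neq0$, so at most one of the $g_q(z)$ equals $1$. If none does, then every $F'_p(x,y)$ is zero. If $g_q(z)=1$, then
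  \[
    F'_q(x,y)=X_q(x,y),\qquad F'_p(x,y)=\ind{X_q(x,y)\neq0}\quad(p\neq q),
  \]
  and these values are either all zero or all nonzero. So $(F'_p)$ is consistent.

  It remains to write the right-hand side of \eqref{eq:recursion} as a sum of terms. Fix $p\in\Pi$.

  \smallskip
  \emph{Step 4: the function $g_pX_p$.}
  Over $\FF_p$, the function $g_p(z)$ is a linear combination of at most $2^R$ monomials $\prod_{r\in M}z_r$ with $\abs{M}\leq p\sqrt R\leq pG$. Thus $g_pX_p$ is a sum of at most $2^RK_p$ functions, one for each pair $(M,a)$. The summand for $(M,a)$ is a function of the inputs
  \[
    u^p_{a,m}\ \ (m\in[d]),\qquad H^p_{a,j}\ \ (j\in[G]),\qquad z_r\ \ (r\in M).
  \]
  There are at most $d+G+pG\leq d_{t+1}$ of them. The three kinds of inputs have depth at most $\tau_t$, $E\beta$ and $\beta$ respectively, so all have depth at most $\tau_{t+1}$. Moreover,
  \[
    \sum_{j\in[G]}\deg_pH^p_{a,j}\leq R\cdot ps=\frac{pB}{E},
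    \qquad
    \sum_{r\in M}\deg_pz_r\leq pG\beta=\frac{pB}{E}.
  \]
  So every product of some of these inputs has degree at most $D_t+2pB/E\leq D_{t+1}$ over $\FF_p$. Each summand is therefore a term of type $(d_{t+1},\tau_{t+1},D_{t+1})$.

  \smallskip
  \emph{Step 5: the functions $J_q$.}
  Fix $q\in\Pi\setminus\{p\}$. Splitting according to the first nonzero string of $y$, we write $J_q=\sum_{r=1}^RJ_{q,r}$, where
  \[
    J_{q,r}:=(1-z_1)\dotsb(1-z_{r-1})\,z_r\;g_q(z)\;\ind{X_q\neq0}.
  \]
  Fix $r$ as well. If $y_r\neq0$, list the indices $a$ with $h^q_a(y_r)=1$ as $a_1<\dotsb<a_\nu$; by Lemma~\ref{lem:sparsify}, $\nu<E$. If $y_r=0$, put $\nu:=0$. The list depends only on $y_r$. For $i\in[E]$, $j\in[G]$ and $m\in[d]$, define Boolean functions of $(x,y)$ by
  \[
    w_{i,j}:=\begin{cases}H^q_{a_i,j}(y),&i\leq\nu,\\0,&i>\nu,\end{cases}
    \qquad\qquad
    v_{i,m}:=\begin{cases}u^q_{a_i,m}(x),&i\leq\nu,\\0,&i>\nu.\end{cases}
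  \]
  Each of them can be evaluated by first reading $y_r$, and then evaluating one known function $H^q_{a,j}$ or $u^q_{a,m}$. So each has depth at most $\beta+\max(E\beta,\tau_t)=\tau_{t+1}$.

  When $z_r=1$, an index $a$ outside the list contributes nothing to $X_q$, because its summand contains the factor $h^q_a(y_r)=0$. Writing $v_i:=(v_{i,1},\dotsc,v_{i,d})$, we thus have
  \[
    X_q=\sum_{i=1}^Ew_{i,1}\dotsb w_{i,G}\;b_q(v_i)\qquad\text{whenever }z_r=1.
  \]
  Since $J_{q,r}=0$ when $z_r=0$, there is a Boolean function $\Psi$ such that, at all points $(x,y)$,
  \[
    J_{q,r}=\Psi\bigl(z,w,b_q(v_1),\dotsc,b_q(v_E)\bigr),
    \qquad\text{where }w:=(w_{i,j})_{i\in[E],\,j\in[G]}.
  \]
  This is an identity between Boolean functions, and we now read it over $\FF_p$. Expand $\Psi$ as a multilinear polynomial in its last $E$ arguments, with coefficients depending on $(z,w)$. Then substitute the polynomial of $b_q$ over $\FF_p$, which has degree at most $\kappa$ by \eqref{eq:cross}. The result is
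  \begin{equation}\label{eq:copy}
    J_{q,r}=\sum_{\substack{M\subset[E]\times[d]\\\abs{M}\leq E\kappa}}\psi_M(z,w)\prod_{(i,m)\in M}v_{i,m}
  \end{equation}
  for some $\FF_p$-valued functions $\psi_M$. The sum has at most $(Ed+1)^{E\kappa}\leq(3\ell ER+1)^{E\kappa}$ summands.

  The summand for $M$ is a function of the coordinates of $z$ and $w$, and of the $v_{i,m}$ with $(i,m)\in M$. These are at most $R+EG+E\kappa\leq3R\leq d_{t+1}$ inputs, each of depth at most $\tau_{t+1}$. To evaluate all of them at once, it is enough to read the whole of $y$ and then to evaluate at most $E\kappa$ of the functions $u^q_{a,m}$. So every product of some of these inputs has depth, and hence degree over $\FF_p$, at most
  \[
    B+E\kappa\tau_t\leq B+2E^2\kappa\beta=2B\leq D_{t+1}.
  \]
  Each summand in \eqref{eq:copy} is therefore a term of type $(d_{t+1},\tau_{t+1},D_{t+1})$.

  \smallskip
  By Steps 4 and 5, the number of terms in $F'_p$ is at most
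  \[
    2^RK_p+\omega R\,(3\ell ER+1)^{E\kappa},
  \]
  which is at most $2^{C_1R(t+1)}$ by \eqref{eq:pieces} and \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
  Define $c$ by
  \[
    \frac1c=3+\frac4{1-\gamma},
  \]
  so that $c=1/7$ when $\gamma=0$. Proposition~\ref{pro:induction} with $t=E$ gives a consistent tuple with the required values at the origin. By \eqref{eq:kappa}, its number of variables is
  \[
    k_E:=EB=C_1E^3R^2=\Theta(E^{1/c}),
  \]
  and its degrees are at most $D_E=(2\ell+2)k_E/E$. Given $k$, let $E\geq2$ be the least integer with $k_E\geq k$. Then $E=\Theta(k^c)$ and $k_E=O(k)$, so $D_E=O(k^{1-c})$. Setting $k_E-k$ of the variables to zero preserves consistency and the values at the origin, and does not increase the degrees.
\end{proof}

\subsection{From polynomials to sets}\label{sec:sets}
We next combine several consistent tuples into one polynomial with prescribed values modulo $\ell$.

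\begin{proposition}\label{pro:polynomial}
  Let $L\subset\ZZ/\ell\ZZ$ and $\lambda\in\overline L$. For every $k\geq1$ there is a polynomial $P\in\ZZ[x_1,\dotsc,x_k]$ of degree $O(k^{1-c})$ such that $P(0)\equiv\lambda\pmod\ell$, and $P(x)\bmod\ell$ lies in $L$ for every nonzero $x\in\{0,1\}^k$.
\end{proposition}

\begin{proof}
  Fix $i<\omega$, and apply Lemma~\ref{lem:main} with $e_p=\ind{p=p_i}$. For each $j\in[\omega]$, lift $F_{p_j}$ to an integer polynomial of the same degree, and raise it to the power $\varphi(Q_j)$, where $\varphi$ is Euler's function. By Euler's theorem and the inequality $\varphi(Q_j)\geq\alpha_j$, the result is congruent to $\ind{F_{p_j}(x)\neq0}$ modulo $Q_j$ at every $x\in\{0,1\}^k$. Combine these $\omega$ polynomials into one integer polynomial $P_i$ by applying the Chinese remainder theorem to each coefficient. Then $\deg P_i=O(k^{1-c})$ and
  \[
    P_i(0)\equiv\ind{i=j}\pmod{Q_j}\qquad(j\in[\omega]).
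  \]
  By consistency, $P_i(x)$ is congruent to $0$ or $1$ modulo $\ell$ for every nonzero $x\in\{0,1\}^k$.

  Put $P_\omega:=1$. Since $\lambda\in\overline L$, there are integers $\mu_1,\dotsc,\mu_\omega$ with residues in $L$ such that $\mu_j\equiv\lambda\pmod{Q_j}$. Let
  \[
    P:=\sum_{i=1}^\omega\mu_i\,(1-P_1)\dotsb(1-P_{i-1})\,P_i.
  \]
  For $x\neq0$ we have $P(x)\equiv\mu_i\pmod\ell$, where $i$ is the least index with $P_i(x)\equiv1\pmod\ell$. At the origin only the $j$-th summand survives modulo $Q_j$, so $P(0)\equiv\mu_j\equiv\lambda\pmod{Q_j}$ for every $j$.
\end{proof}

The passage from a polynomial to a set system follows Grolmusz \cite{Gro} and Kutin \cite{Kut}, the latter building on a technique of Frankl.

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
  Take $P$ from Proposition~\ref{pro:polynomial}, and let $D=O(k^{1-c})$ be its degree. There are $c_S\in\{0,\dotsc,\ell-1\}$ such that
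  \[
    P(1-x_1,\dotsc,1-x_k)\equiv\sum_{S\subset[k],\ \abs{S}\leq D}c_S\prod_{i\in S}x_i\pmod\ell
    \qquad\text{for all }x\in\{0,1\}^k.
  \]
  The ground set consists of the triples $(S,\sigma,j)$ with $S\subset[k]$, $\abs{S}\leq D$, $\sigma\in[k]^S$ and $1\leq j\leq c_S$. It has at most $\ell(k+1)^{2D}$ elements. For a word $\pi\in[k]^k$, let $A_\pi$ be the set of triples in which $\sigma$ is the restriction of $\pi$ to $S$.

  Every $A_\pi$ has size $\sum_Sc_S\equiv P(0)\equiv\lambda\pmod\ell$. For words $\pi\neq\pi'$,
  \[
    \abs{A_\pi\cap A_{\pi'}}=\sum_Sc_S\prod_{i\in S}\ind{\pi_i=\pi'_i}
    \equiv P\bigl(\ind{\pi_1\neq\pi'_1},\dotsc,\ind{\pi_k\neq\pi'_k}\bigr)\pmod\ell,
  \]
  and this residue lies in $L$. Since $\lambda\notin L$, the $k^k$ sets $A_\pi$ are distinct.

  Define $\varepsilon$ by $1+\varepsilon=1/(1-c)$, so that $\varepsilon=1/6$ when $c=1/7$. The logarithm of the size of the ground set is $O(k^{1-c}\log k)$. For large $n$, this is at most $\log n$ if
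  \[
    k=\Bigl\lfloor c'\Bigl(\frac{\log n}{\log\log n}\Bigr)^{1+\varepsilon}\Bigr\rfloor
  \]
  with $c'=c'(\ell)>0$ small enough. For this $k$ we have $\log k^k=\Omega\bigl((\log n)^{1+\varepsilon}/(\log\log n)^\varepsilon\bigr)$.
\end{proof}

\begin{remark}\label{rem:symmetric}
  The polynomial in Proposition~\ref{pro:polynomial} cannot be symmetric when $\ell=6$, $\abs{L}=2$, $\lambda\in\overline L\setminus L$ and $k$ is large. Indeed, the two elements of $L$ then differ by a unit, so after an affine change of values $L=\{0,1\}$. If $P$ is constant modulo $6$ away from the origin, then its degree is at least $k$. Otherwise $P(1,x_2,\dotsc,x_k)\bmod6$ is a nonconstant symmetric Boolean function of $k-1$ variables. By a theorem of Sun, Sun, Wang, Wu, Xia and Zheng \cite{SSWWXZ}, such a function has degree at least $2(k-1)/7$ modulo~$6$.

  When $\lambda\notin\overline L$, no polynomial of sublinear degree has the values required in Proposition~\ref{pro:polynomial}, whatever $\ell$ is. In that case, for some $i$, Lemma~\ref{lem:binomial} expresses the indicator of the origin modulo $p_i$ as a combination of the functions $\binom{P(x)}{j}$ with $j<Q_i$, and so $k\leq(Q_i-1)\deg P$.
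\end{remark}

\section{The upper bound}\label{sec:upper}

The polynomial bound for boxes follows from \cite{BFKS}. For completeness we give a short proof by the argument of Frankl and Wilson \cite{FW}.

\begin{proposition}\label{pro:upper}
  Let $L\subset\ZZ/\ell\ZZ$ and $\lambda\notin\overline L$. Suppose that all sets in $\cA\subset2^{[n]}$ have size congruent to $\lambda$ modulo $\ell$, and that their pairwise intersections have sizes in $L$ modulo $\ell$. Then $\abs{\cA}\leq\sum_{j<\ell}\binom nj$.
\end{proposition}

\begin{proof}
  Choose $i$ such that no element of $L$ is congruent to $\lambda$ modulo $Q_i$. Then the matrix with entries $\ind{\abs{A\cap A'}\equiv\lambda\bmod Q_i}$, for $A,A'\in\cA$, is the identity. By Lemma~\ref{lem:binomial}, over $\FF_{p_i}$ it is a linear combination of the matrices with entries $\binom{\abs{A\cap A'}}{j}$, for $j<Q_i$. The $j$-th of these is $W_jW_j^\top$, where $W_j$ records which $j$-element subsets of $[n]$ lie in which members of $\cA$. Its rank is thus at most $\binom nj$, and the bound follows by subadditivity of rank.
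\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
  If $L$ is a box, split an $(\ell,L)$-Oddtown according to the sizes of its members modulo $\ell$. Proposition~\ref{pro:upper} applies to every part, and so $f_{\ell,L}(n)\leq\ell\sum_{j<\ell}\binom nj$. If $L$ is not a box, then $\omega\geq2$ and there is $\lambda\in\overline L\setminus L$. Theorem~\ref{thm:construction} then gives $(\ell,L)$-Oddtowns of superpolynomial size.
\end{proof}

\section{Matching vectors, graphs and codes}\label{sec:consequences}

Let $p\neq q$ be primes, and take $\ell=pq$ and $L=\{p,q\}$. Then $0\in\overline L\setminus L$. The characteristic vectors of the sets in Theorem~\ref{thm:construction} are vectors $v_1,\dotsc,v_K\in\{0,1\}^n$ with
\begin{equation}\label{eq:vectors}
  v_i\cdot v_i\equiv0\pmod{pq},\qquad v_i\cdot v_j\equiv p\text{ or }q\pmod{pq}\quad(i\neq j).
\end{equation}
Solving the bound of that theorem for $n$, and discarding surplus vectors, we see that such vectors exist for every large $K$ with
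\begin{equation}\label{eq:dimension}
  n\leq\exp\bigl(O_{p,q}\bigl((\log K)^{6/7}(\log\log K)^{1/7}\bigr)\bigr).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:mv}]
  Choose distinct primes $p,q$ dividing $m$, and put $u_i:=(m/pq)v_i$. Modulo $m$, the product $u_i\cdot v_j$ is $0$ if $i=j$, and is $m/q$ or $m/p$ otherwise.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graph}]
  Join $i$ and $j$ if $v_i\cdot v_j\equiv q\pmod{pq}$. By \eqref{eq:vectors}, the Gram matrix of $v_1,\dotsc,v_K$ is congruent modulo $p$ to $q$ times the adjacency matrix of this graph, and modulo $q$ to $p$ times the adjacency matrix of its complement. So both ranks are at most $n$, and \eqref{eq:dimension} applies.
\end{proof}

The last proof is Efremenko's construction \cite{Efr}, see also \cite{DGY}, applied to \eqref{eq:vectors}.

\begin{proof}[Proof of Corollary~\ref{cor:ldc}]
  Choose distinct $p,q\in\{2,3,5\}$ different from the characteristic of $\FF$, and put $m:=pq\leq15$. Let $\zeta$ be a primitive $m$-th root of unity in an extension $\KK$ of $\FF$, and let $T\colon\KK\to\FF$ be an $\FF$-linear map with $T(1)=1$. Define $c_0,c_1,c_2\in\KK$ by
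  \[
    c_0+c_1Z+c_2Z^2=\frac{(Z-\zeta^p)(Z-\zeta^q)}{(1-\zeta^p)(1-\zeta^q)}.
  \]
  By \eqref{eq:vectors}, we have $\sum_{t=0}^2c_t\zeta^{t\,v_i\cdot v_j}=\ind{i=j}$.

  The places of the code are the triples $(t,e,w)\in\{0,1,2\}\times\ZZ/m\ZZ\times(\ZZ/m\ZZ)^n$, and
  \[
    \cC(\xi)_{t,e,w}:=T\Bigl(c_t\sum_{j=1}^K\xi_j\zeta^{e+w\cdot v_j}\Bigr).
  \]
  The length is $N=3m^{n+1}$, which satisfies the stated bound by \eqref{eq:dimension}.

  To recover $\xi_i$, choose $w$ uniformly at random and add the entries in the places $(t,-w\cdot v_i,w+tv_i)$ for $t=0,1,2$. If these entries are not corrupted, their sum is
  \[
    T\Bigl(\sum_{j=1}^K\xi_j\zeta^{w\cdot(v_j-v_i)}\sum_{t=0}^2c_t\zeta^{t\,v_i\cdot v_j}\Bigr)=T(\xi_i)=\xi_i.
  \]
  Each place is read for at most one value of $w$. So the probability of reading a corrupted place is at most $\delta N/m^n=3m\delta\leq45\delta$.
\end{proof}

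\end{document}
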